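\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[Classification at Gromov--Hausdorff distance zero]{The classification problem for metric spaces at Gromov--Hausdorff distance zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Compact metric spaces at Gromov--Hausdorff distance zero are isometric. For arbitrary Polish metric spaces, distance zero is a strictly coarser relation than isometry. Ben Yaacov, Doucha, Nies, and Tsankov asked whether it is Borel reducible to the orbit equivalence relation of a Polish group action. We show that it is, so that it has exactly the same complexity as isometry. The same holds for the Banach--Mazur, Kadets, and Lipschitz distances, and for the completely bounded distance between separable operator spaces. These results come from a single theorem: approximate isomorphism of structures in any countable language is continuously reducible to the action of one fixed Polish group on a compact space.
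\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many classes of spaces carry a distance that measures how far two of their members are from being isomorphic. The standard examples are the Gromov--Hausdorff distance between metric spaces, the Banach--Mazur and Kadets distances between Banach spaces, and the completely bounded distance between operator spaces. For compact metric spaces and finite-dimensional normed spaces, these distances separate non-isometric objects. In general they do not. Given a countable dense set $A\subset(1,2)$, take one pair of points at distance $r$ for each $r\in A$, and let all other nonzero distances be $2$. Different sets $A$ give non-isometric spaces, but any two of these spaces are at Gromov--Hausdorff distance zero. Each of the distances therefore defines a classification problem of its own.

Such problems are compared by Borel reducibility. An equivalence relation $E$ on a standard Borel space is \emph{Borel reducible} to another one, $F$, if some Borel map $\varphi$ satisfies
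\[
x\mathrel{E}y\iff\varphi(x)\mathrel{F}\varphi(y).
\]
The relation $E$ is \emph{smooth} if $F$ can be taken to be equality of reals. It is \emph{classifiable by orbits} if $F$ can be taken to be the orbit equivalence relation of a continuous action of a Polish group on a Polish space. We call $E$ a \emph{complete orbit equivalence relation} if it is classifiable by orbits and every other such relation is Borel reducible to it.

Exact isomorphism is well understood in these terms. Isometry of Polish metric spaces is a complete orbit equivalence relation, by Clemens and Gao--Kechris \cite{Clemens,GK}, and so is homeomorphism of compact metrizable spaces, by Zielinski \cite{Zielinski}. Elliott, Farah, Paulsen, Rosendal, Toms, and T\"ornquist \cite{EFPRTT} showed that isomorphism of separable metric structures is always classifiable by orbits. Compactness lowers the complexity. Argerami, Coskey, Kalantar, Kennedy, Lupini, and Sabok \cite{ACKKLS} proved that isomorphism is smooth for finitely generated operator systems and, more generally, for proper metric structures. Their argument is that a sequence of ever better approximate isomorphisms between proper structures accumulates at an exact one. Hence distance zero, isomorphism, and equality of theories all coincide \cite[Lemma 4.2 and Proposition 5.3]{ACKKLS}. Malicki \cite{Malicki} later classified locally compact structures by countable ones.

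Much less is known about distance zero when compactness is absent. Write $E_{GH}$ for the relation of having Gromov--Hausdorff distance zero between Polish metric spaces. Ben Yaacov, Doucha, Nies, and Tsankov \cite{BDNT} proved that the classes of $E_{GH}$ are Borel, and asked whether $E_{GH}$ is classifiable by orbits. C\'uth, Doucha, and Kurka \cite{CDK1,CDK2} took up this question. They showed that every orbit equivalence relation is Borel reducible to $E_{GH}$, and that the Banach--Mazur, Kadets, and Lipschitz distances lead to equivalent problems. They also showed that $E_1$, the standard obstruction to classification by orbits \cite{KL}, is not Borel reducible to $E_{GH}$. Kurka \cite{Kurka} then proved that the Gromov--Hausdorff distance is universal in a class of pseudometrics induced by Polish group actions. As far as we know, the question itself has remained open.

In this paper we answer it affirmatively: $E_{GH}$ is a complete orbit equivalence relation (Theorem \ref{Theorem: GH}). In particular, one can transform Polish metric spaces in a Borel way so that two spaces are at distance zero precisely when their transforms are isometric. The other distances mentioned above have the same complexity (Theorem \ref{Theorem: linear} and Corollary \ref{Corollary: others}). The upper bounds, which are the new part, are instances of a general result on approximate isomorphism of structures (Theorem \ref{Theorem: main}).

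The proof, like that of \cite{ACKKLS}, uses compactness, but it applies to structures that are not proper. Approximate isomorphisms need no longer accumulate on the structures themselves. They do, however, induce an exact isomorphism between certain \emph{compact} sets of $[0,1]$-valued functions on tuples. The role of the theory is played by the values of infinite games, which are computed from such functions by iterating suprema and infima. The difficulty is that the compact sets depend on the approximate isomorphisms, for which no Borel choice is available. We get around this by constructing, once and for all, a tower of metric spaces on which the game values can be read off. The tower is so homogeneous that every isomorphism between such compact sets is implemented by one of its automorphisms. Thus the reduction never has to compute the compact sets.

Several ingredients are borrowed. Replacing a structure by its tree of tuples goes back to Friedman and Stanley \cite{FS}, and the transfinite computation of the Gromov--Hausdorff distance is from \cite{BDNT}. Obtaining a group action from a homogeneous ambient space is the method of \cite{GK,EFPRTT,Zielinski}. Each level of the tower is a variant of Kat\v{e}tov's construction of the Urysohn space \cite{Katetov}; see \cite{BY,Doucha,Kubis} for related universal objects.

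Section \ref{Section: parametrizing} introduces the parametrizations, and Section \ref{Section: tower} constructs the tower. The general theorem is proved in Section \ref{Section: structures} and applied to metric, Banach, and operator spaces in Section \ref{Section: spaces}. Two auxiliary lemmas, whose proofs use standard methods, are established in Appendices \ref{Appendix: covers} and \ref{Appendix: linear}.

Throughout, a \emph{Polish metric space} is a nonempty complete separable metric space, and Banach and operator spaces are separable and nonzero. The set $\N$ contains $0$, and $s^\frown i$ is the sequence $s$ followed by $i$. The word \emph{increasing} is used in the weak sense.

\section{Parametrizing structures and their distances}\label{Section: parametrizing}

\subsection{Structures}

A \emph{language} $\mathcal{L}$ is a sequence $(n_k,W_k)_{k\in\N}$, where $n_k\geq1$ is an integer and $(W_k,w_k)$ is a Polish metric space of diameter at most $1$. Finite languages are included by letting all but finitely many $W_k$ be singletons. An \emph{$\mathcal{L}$-structure} is a sequence $x=(x_k)$ of functions $x_k\colon\N^{n_k}\to W_k$. With the topology of pointwise convergence, the $\mathcal{L}$-structures form a Polish space $\Str(\mathcal{L})$.

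A \emph{correspondence} is a set $C\subset\N\times\N$ both of whose projections are equal to $\N$. Its \emph{distortion} with respect to $x,y\in\Str(\mathcal{L})$ is
\[
\dis_{x,y}(C)=\sup w_k\bigl(x_k(a_1,\ldots,a_{n_k}),\,y_k(b_1,\ldots,b_{n_k})\bigr),
\]
where the supremum is over all $k\in\N$ and all pairs $(a_1,b_1),\ldots,(a_{n_k},b_{n_k})$ in $C$.

\begin{definition}
Let $\Delta(x,y)$ be the infimum of $\dis_{x,y}(C)$ over all correspondences $C$. The structures $x$ and $y$ are \emph{approximately isomorphic} if $\Delta(x,y)=0$.
\end{definition}

Since correspondences can be composed and inverted, $\Delta$ is a pseudometric, and approximate isomorphism is an equivalence relation.

\subsection{Metric spaces}\label{Subsection: metric}

We code a Polish metric space by a pseudometric $x$ on $\N$, the space being the Hausdorff completion $X$ of $(\N,x)$. Such a code is a structure with one binary function, taking values in $[0,\infty)$ with the metric $\min\{1,|s-t|\}$.

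The Gromov--Hausdorff distance of two metric spaces is half the infimum of the distortions of the correspondences between them \cite[Theorem 7.3.25]{BBI}. It does not change on passing to dense subsets. Therefore
\begin{equation}\label{Equation: GH}
\Delta(x,y)=\min\{1,\,2d_{GH}(X,Y)\}.
\end{equation}

\subsection{Banach spaces and operator spaces}

Let $V$ be a vector space with a countably infinite basis over $\mathbb{Q}$ in the real case, and over $\mathbb{Q}(i)$ in the complex case. A Banach space is coded by a seminorm on $V$. An operator space is coded by a sequence of seminorms on the spaces $M_n(V)$ satisfying Ruan's axioms; this is the parametrization $\Xi$ of \cite[Section 2.3]{ACKKLS}.

For operator spaces $X$ and $Y$, the distance $d_{cb}(X,Y)$ is the infimum of $\|u\|_{cb}\|u^{-1}\|_{cb}$ over all complete isomorphisms $u\colon X\to Y$. The Banach--Mazur distance $d_{BM}$ is defined in the same way with the usual operator norm. These distances are multiplicative, so ``distance zero'' means that they are equal to $1$. The following lemma is proved in Appendix \ref{Appendix: linear}.

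\begin{lemma}\label{Lemma: coding}
The dimension of an operator space is a Borel function of its code. There are a language $\mathcal{L}$ and a Borel map assigning to each code of an infinite-dimensional operator space $X$ an $\mathcal{L}$-structure $x$, in such a way that
\[
\Delta(x,y)=\min\{1,\tfrac12\log d_{cb}(X,Y)\}.
\]
The same statements hold for real or complex Banach spaces, with $d_{BM}$ in place of $d_{cb}$.
\end{lemma}

\section{A homogeneous tower of metric spaces}\label{Section: tower}

In this section we construct the Polish group action to which approximate isomorphism will be reduced. Nothing here depends on a language or a structure. All metric spaces in this section have diameter at most $1$, and products carry the maximum metric.

\subsection{Generic covers}

\begin{definition}
A \emph{cover} of a Polish metric space $T$ is a $1$-Lipschitz map $p\colon M\to T$, where $M$ is a Polish metric space. An \emph{extension problem} for $p$ consists of points $b_1,\ldots,b_m\in M$ (with $m\geq0$), numbers $r_1,\ldots,r_m\in[0,1]$, and a point $t\in T$ such that, for all $i$ and $j$,
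\[
|r_i-r_j|\leq d(b_i,b_j)\leq r_i+r_j\qquad\text{and}\qquad d(t,p(b_i))\leq r_i.
\]
The \emph{error} of a point $b\in M$ is the largest of the numbers $d(p(b),t)$ and $|d(b,b_i)-r_i|$. The cover is \emph{generic} if every extension problem admits points of arbitrarily small error.
\end{definition}

The next lemma is a relative form of the existence and uniqueness of the Urysohn sphere. Its proof is in Appendix \ref{Appendix: covers}.

\begin{lemma}\label{Lemma: covers}
Let $T$ be a Polish metric space.
\begin{enumerate}
\item There is a generic cover of $T$.
\item For a generic cover, every extension problem admits a point of error zero. In particular, a generic cover is surjective.
\item If $p\colon M\to T$ and $p'\colon M'\to T$ are generic covers, then there is a surjective isometry $g\colon M\to M'$ such that $p'\circ g=p$.
\end{enumerate}
\end{lemma}

\subsection{The construction}

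For $n\in\N$ let $Q_n=[0,1]^{\N^n}$, with the product topology and the pointwise order. This is a compact metrizable space, and $Q_0=[0,1]$. Define increasing maps $q_n\colon Q_{n+1}\to Q_n$ by
\[
(q_nf)(s)=\begin{cases}\sup_{i\in\N}f(s^\frown i)&\text{if $n$ is even,}\\[2pt] \inf_{i\in\N}f(s^\frown i)&\text{if $n$ is odd.}\end{cases}
\]
These maps are not continuous. Let $q_n^j$ be defined by the same formulas, with $i$ restricted to $\{0,\ldots,j\}$. Then $q_n^j$ is continuous and increasing. As $j\to\infty$, the sequence $q_n^jf$ converges to $q_nf$ in $Q_n$. It is increasing in $j$ when $n$ is even, and decreasing in $j$ when $n$ is odd.

For a nonempty compact set $K\subset Q_n$, denote by $L(K)$ the set of continuous increasing functions from $K$ to $[0,1]$. With the uniform distance, $L(K)$ is a Polish metric space.

We now define, by recursion on $n$, Polish metric spaces $M_n$ and $1$-Lipschitz maps
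\[
\pi_n\colon M_n\to L(Q_n)\qquad\text{and}\qquad\sigma_n\colon M_{n+1}\to M_n.
\]
Let $M_0$ be a single point, which $\pi_0$ sends to the identity function of $[0,1]$. Suppose that $M_n$ and $\pi_n$ have been defined. For a nonempty compact set $K\subset Q_{n+1}$, let $T_n(K)$ be the set of pairs $(a,\ell)\in M_n\times L(K)$ such that, for every $f\in K$,
\[
\begin{cases}\ell(f)\leq\pi_n(a)(q_nf)&\text{if $n$ is even,}\\ \ell(f)\geq\pi_n(a)(q_nf)&\text{if $n$ is odd.}\end{cases}
\]
This is a closed subset of $M_n\times L(K)$. It contains the pair $(a,\pi_n(a)\circ q_n^j|_K)$ for all $a$ and $j$, so it is a Polish metric space. Using Lemma \ref{Lemma: covers}, choose $M_{n+1}$, $\sigma_n$, and $\pi_{n+1}$ so that
\[
(\sigma_n,\pi_{n+1})\colon M_{n+1}\to T_n(Q_{n+1})
\]
is a generic cover.

Let $H$ be the group of sequences $g=(g_n)$, where $g_n$ is a surjective isometry of $M_n$ and
\[
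\sigma_n\circ g_{n+1}=g_n\circ\sigma_n\qquad(n\in\N).
\]
Elements of $H$ are not required to preserve the maps $\pi_n$. The group $H$ is closed in the product of the isometry groups of the spaces $M_n$, and hence it is Polish. Let $Y_n$ be the compact metrizable space of $1$-Lipschitz functions from $M_n$ to $[0,1]$, with the topology of pointwise convergence. Then $H$ acts continuously on $Y_n$ by $g\cdot F=F\circ g_n^{-1}$. Finally, define continuous maps
\[
\Theta_n\colon Q_n\to Y_n,\qquad\Theta_n(f)(a)=\pi_n(a)(f).
\]

\begin{lemma}\label{Lemma: quantifier}
Suppose that $g\in H$ and $f,f'\in Q_{n+1}$ satisfy $g\cdot\Theta_{n+1}(f)=\Theta_{n+1}(f')$. Then $g\cdot\Theta_n(q_nf)=\Theta_n(q_nf')$.
\end{lemma}

\begin{proof}
Assume that $n$ is even. We claim that, for every $a\in M_n$,
\begin{equation}\label{Equation: fibres}
\Theta_n(q_nf)(a)=\sup\{\Theta_{n+1}(f)(b):\sigma_n(b)=a\}.
\end{equation}
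A generic cover is surjective, so the right-hand side is the supremum of $\ell(f)$ over all $\ell$ with $(a,\ell)\in T_n(Q_{n+1})$. This is at most $\pi_n(a)(q_nf)$ by definition. It is at least $\pi_n(a)(q_n^jf)$ for every $j$, and these numbers converge to $\pi_n(a)(q_nf)$. This proves \eqref{Equation: fibres}.

The isometry $g_{n+1}$ maps the fibre of $\sigma_n$ over $a$ onto the fibre over $g_n(a)$. Applying \eqref{Equation: fibres} to $f$ and to $f'$ gives $\Theta_n(q_nf)(a)=\Theta_n(q_nf')(g_n(a))$, as required. For odd $n$, use infima instead.
\end{proof}

\subsection{Homogeneity}

\begin{definition}\label{Definition: matching}
A \emph{matching} is a sequence of nonempty compact sets $R_n\subset Q_n\times Q_n$ such that
\begin{enumerate}
\item $R_0$ is contained in the diagonal;
\item if $(f,f')\in R_{n+1}$, then $(q_nf,q_nf')\in R_n$;
\item if $(e,e')\in R_n$ and $(f,f')\in R_n$, then $e\leq f$ if and only if $e'\leq f'$.
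\end{enumerate}
\end{definition}

By (3), $R_n$ is the graph of an order isomorphism between its two projections. Since $R_n$ is compact, this isomorphism is a homeomorphism.

\begin{proposition}\label{Proposition: homogeneity}
For every matching $(R_n)$ there is $g\in H$ such that $g\cdot\Theta_n(f)=\Theta_n(f')$ for all $n\in\N$ and all $(f,f')\in R_n$.
\end{proposition}

The main point is that $M_{n+1}$ remains generic when the functions $\pi_{n+1}(b)$ are restricted to an arbitrary compact set. We begin with an approximation lemma, whose first step is a weak form of Nachbin's extension theorem \cite{Nachbin}.

\begin{lemma}\label{Lemma: approximation}
Let $K\subset Q_{n+1}$ be nonempty and compact, $(a,\ell)\in T_n(K)$, and $\varepsilon>0$. There is $v_0\in L(Q_{n+1})$ such that $(a,v_0)\in T_n(Q_{n+1})$ and $|v_0-\ell|\leq\varepsilon$ on $K$.
\end{lemma}

\begin{proof}
Choose positive numbers $c_s$, for $s\in\N^{n+1}$, with finite sum. Set
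\[
\eta(f,e)=\sum_s c_s\max\{f(s)-e(s),0\}.
\]
The function $\eta$ is continuous on $Q_{n+1}\times Q_{n+1}$ and increasing in $f$, and it vanishes exactly when $f\leq e$. Since $\ell$ is increasing, $\eta$ has no zero on the compact set
\[
\{(f,e)\in K\times K:\ell(e)\leq\ell(f)-\varepsilon\}.
\]
Pick $N>0$ such that $N\eta\geq1$ on this set, and define
\[
u(f)=\min\Bigl\{1,\ \min_{e\in K}\bigl(\ell(e)+N\eta(f,e)\bigr)\Bigr\}.
\]
Then $u\in L(Q_{n+1})$, and $\ell-\varepsilon\leq u\leq\ell$ on $K$.

Let $u_j=\pi_n(a)\circ q_n^j\in L(Q_{n+1})$. If $n$ is even, then $u_j$ increases pointwise to $\pi_n(a)\circ q_n$, which dominates $\ell$ on $K$. By Dini's theorem, applied to $\max\{\ell-u_j,0\}$, there is $j$ such that $u_j\geq\ell-\varepsilon$ on $K$. We take $v_0=\min\{u,u_j\}$. If $n$ is odd, we find in the same way $j$ such that $u_j\leq\ell+\varepsilon$ on $K$, and we take $v_0=\max\{u,u_j\}$.
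\end{proof}

\begin{lemma}\label{Lemma: restriction}
For every nonempty compact set $K\subset Q_{n+1}$, the map
\[
p_K\colon M_{n+1}\to T_n(K),\qquad p_K(b)=\bigl(\sigma_n(b),\,\pi_{n+1}(b)|_K\bigr),
\]
is a generic cover.
\end{lemma}

\begin{proof}
The map $p_K$ is $1$-Lipschitz. Consider an extension problem for $p_K$, given by $b_1,\ldots,b_m$, $r_1,\ldots,r_m$, and $(a,\ell)\in T_n(K)$. Writing $v_i=\pi_{n+1}(b_i)$, we have
\begin{equation}\label{Equation: problem}
d(a,\sigma_n(b_i))\leq r_i\qquad\text{and}\qquad|\ell-v_i|\leq r_i\ \text{ on }K.
\end{equation}
Fix $\varepsilon>0$. It suffices to find $v\in L(Q_{n+1})$ such that
\begin{enumerate}
\item[(a)] $(a,v)\in T_n(Q_{n+1})$;
\item[(b)] $|v-v_i|\leq r_i$ on all of $Q_{n+1}$, for $1\leq i\leq m$;
\item[(c)] $|v-\ell|\leq\varepsilon$ on $K$.
\end{enumerate}
Indeed, by (a), (b), and \eqref{Equation: problem}, the points $b_i$, the numbers $r_i$, and the pair $(a,v)$ form an extension problem for the generic cover $(\sigma_n,\pi_{n+1})$. By (c), a point of error zero for that problem has error at most $\varepsilon$ for the original one.

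Let $v_0$ be given by Lemma \ref{Lemma: approximation}. If $m=0$, take $v=v_0$. Otherwise set
\[
v^-=\max_{1\leq i\leq m}(v_i-r_i),\qquad v^+=\min_{1\leq i\leq m}(v_i+r_i),\qquad v=\min\{\max\{v_0,v^-\},v^+\}.
\]
Since $\|v_i-v_j\|\leq d(b_i,b_j)\leq r_i+r_j$, we have $v^-\leq v^+$. Thus $v(f)$ is the point of the interval $[v^-(f),v^+(f)]$ nearest to $v_0(f)$. This gives (b). For $f\in K$ the interval contains $\ell(f)$ by \eqref{Equation: problem}, which gives (c). The function $v$ is continuous and increasing, and
\begin{equation}\label{Equation: sandwich}
\min\{v_0,v^+\}\leq v\leq\max\{v_0,v^-\}.
\end{equation}
As $v^+\geq0$ and $v^-\leq1$, it follows that $v\in L(Q_{n+1})$.

It remains to check (a). Since $\pi_n$ is $1$-Lipschitz, \eqref{Equation: problem} gives
\[
\|\pi_n(a)-\pi_n(\sigma_n(b_i))\|\leq r_i.
\]
If $n$ is even, then
\[
v_i\leq\pi_n(\sigma_n(b_i))\circ q_n\leq\pi_n(a)\circ q_n+r_i\qquad(1\leq i\leq m).
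\]
So both $v^-$ and $v_0$ lie below $\pi_n(a)\circ q_n$, and so does $v$ by \eqref{Equation: sandwich}. If $n$ is odd, then in the same way both $v^+$ and $v_0$ lie above $\pi_n(a)\circ q_n$, and so does $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Proposition: homogeneity}]
We construct surjective isometries $g_n$ of $M_n$, commuting with the maps $\sigma_n$, such that
\begin{equation}\label{Equation: induction}
\pi_n(a)(f)=\pi_n(g_n(a))(f')\qquad\text{for }a\in M_n\text{ and }(f,f')\in R_n.
\end{equation}
This is the required identity. For $n=0$ it holds with $g_0$ the identity map, because $R_0$ lies in the diagonal.

Suppose that $g_n$ is given. The set $R_{n+1}$ is the graph of a homeomorphism and order isomorphism $h\colon K\to K'$ between compact subsets of $Q_{n+1}$. Hence $\ell\mapsto\ell\circ h$ is an isometry of $L(K')$ onto $L(K)$. By Definition \ref{Definition: matching}(2) and \eqref{Equation: induction},
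\[
\pi_n(g_n^{-1}(a))(q_nf)=\pi_n(a)(q_nh(f))\qquad\text{for }a\in M_n\text{ and }f\in K.
\]
It follows that
\[
J(a,\ell)=(g_n^{-1}(a),\ell\circ h)
\]
defines an isometry of $T_n(K')$ onto $T_n(K)$. By Lemma \ref{Lemma: restriction}, both $p_K$ and $J\circ p_{K'}$ are generic covers of $T_n(K)$. Lemma \ref{Lemma: covers}(3) provides a surjective isometry $g_{n+1}$ of $M_{n+1}$ such that
\[
J\circ p_{K'}\circ g_{n+1}=p_K.
\]
The first coordinate of this identity says that $\sigma_n\circ g_{n+1}=g_n\circ\sigma_n$. The second coordinate is \eqref{Equation: induction} for $n+1$.
\end{proof}

\section{The classification of structures up to approximate isomorphism}\label{Section: structures}

We keep the notation of Section \ref{Section: tower}. Let $Y=\prod_n Y_n^{\N}$, with the diagonal action of $H$. This is a continuous action of a Polish group on a compact metrizable space.

\begin{theorem}\label{Theorem: main}
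For every language $\mathcal{L}$ there is a continuous map $\Phi\colon\Str(\mathcal{L})\to Y$ such that $x$ and $y$ are approximately isomorphic if and only if $\Phi(x)$ and $\Phi(y)$ lie in the same $H$-orbit.
\end{theorem}

The map $\Phi$ will record, through the maps $\Theta_n$, the payoffs of the games in which $x$ is compared with other structures. We first show that the orbit of $\Phi(x)$ determines the values of these games. We then show that it depends only on the approximate isomorphism class of $x$.

\subsection{Games and their values}

A \emph{game} is a sequence $f=(f_n)\in\prod_nQ_n$ such that $f_n(s)\leq f_{n+1}(s^\frown i)$ for all $n$, $s$, and $i$. One should think of two players who choose natural numbers in turn. The first tries to maximize the supremum of the payoffs $f_n$ along the play, and the second tries to minimize it.

For countable ordinals $\alpha$ define $f^\alpha\in\prod_nQ_n$ by
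\[
f_n^0=f_n,\qquad f_n^{\alpha+1}=q_nf_{n+1}^\alpha,\qquad f_n^\lambda=\sup_{\alpha<\lambda}f_n^\alpha\quad(\lambda\text{ a limit ordinal}).
\]
We have $f^0\leq f^1$ and the maps $q_n$ are increasing, so $f^\alpha$ increases with $\alpha$. There are only countably many coordinates, and hence $f^\alpha$ is constant from some countable ordinal on. Denote this eventual value by $f^\infty$. It satisfies
\[
f_n\leq f_n^\infty=q_nf_{n+1}^\infty.
\]
The \emph{value} of the game is the number $\val(f)=f_0^\infty\in[0,1]$.

\begin{lemma}\label{Lemma: value invariant}
Let $e$ and $f$ be games. If some $g\in H$ satisfies $g\cdot\Theta_n(e_n)=\Theta_n(f_n)$ for all $n$, then $\val(e)=\val(f)$.
\end{lemma}

\begin{proof}
We prove by induction on $\alpha$ that $g\cdot\Theta_n(e_n^\alpha)=\Theta_n(f_n^\alpha)$ for all $n$. The successor step is Lemma \ref{Lemma: quantifier}. If $\lambda$ is a countable limit ordinal and the sequence $(\alpha_j)$ increases to $\lambda$, then $e_n^{\alpha_j}\to e_n^\lambda$ and $f_n^{\alpha_j}\to f_n^\lambda$ in $Q_n$. The limit step therefore follows from the continuity of $\Theta_n$ and of the action.

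Now take $n=0$ and $\alpha$ large. Since $M_0$ is a point and $\Theta_0(c)$ is the constant function $c$, we obtain $\val(e)=\val(f)$.
\end{proof}

Fix a language $\mathcal{L}$. To $x,z\in\Str(\mathcal{L})$ we associate the back-and-forth game $f^{x,z}$, as follows. Given $s=(s_0,\ldots,s_{n-1})\in\N^n$, we regard $s_i$ as a point of $x$ if $i\equiv0,3\pmod4$, and as a point of $z$ otherwise. The \emph{pairs of $s$} are
\[
(s_0,s_1),\quad(s_3,s_2),\quad(s_4,s_5),\quad(s_7,s_6),\quad\ldots,
\]
as far as both entries are defined. In each pair the point of $x$ comes first. Set
\[
f^{x,z}_n(s)=\max w_k\bigl(x_k(a_1,\ldots,a_{n_k}),\,z_k(b_1,\ldots,b_{n_k})\bigr),
\]
where $k\leq n$ and $(a_1,b_1),\ldots,(a_{n_k},b_{n_k})$ range over the pairs of $s$. The maximum of the empty set is taken to be $0$. Then $f^{x,z}$ is a game. Each coordinate of $f_n^{x,z}$ is a maximum of finitely many continuous functions of $(x,z)$, so the map $(x,z)\mapsto f_n^{x,z}\in Q_n$ is continuous.

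\begin{lemma}\label{Lemma: value distance}
For all $x,z\in\Str(\mathcal{L})$ we have $\val(f^{x,z})=\Delta(x,z)$.
\end{lemma}

\begin{proof}
Write $f=f^{x,z}$. Let $C$ be a correspondence and $r=\dis_{x,z}(C)$. Call $s\in\N^n$ \emph{good} if all its pairs belong to $C$. For a good $s$ we have $f_n(s)\leq r$. If $n$ is even, then $s^\frown i$ is good for every $i$, because it has the same pairs as $s$. If $n$ is odd, then $s^\frown i$ is good for some $i$, because $C$ is a correspondence. By induction on $\alpha$, it follows that $f_n^\alpha(s)\leq r$ for all $n$ and all good $s\in\N^n$. In particular $\val(f)\leq r$.

Conversely, suppose that $\val(f)<r$. We choose $s_0,s_1,\ldots$ so that
\[
f_n^\infty(s_0,\ldots,s_{n-1})<r\qquad\text{for every }n.
\]
Since $f_n^\infty=q_nf_{n+1}^\infty$, any choice of $s_n$ is allowed when $n$ is even, and some choice is allowed when $n$ is odd. We can thus arrange that $s_{4j}=s_{4j+2}=j$ for all $j$. The pairs of the resulting infinite sequence form a correspondence. Its distortion is at most $r$, because $f_n\leq f_n^\infty$ for all $n$. Hence $\Delta(x,z)\leq r$.
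\end{proof}

\subsection{Limits of approximate isomorphisms}

The following lemma is a loose analogue of \cite[Proposition 5.3]{ACKKLS} for structures that are not proper. It turns a sequence of approximate isomorphisms into an exact isomorphism between compact sets.

\begin{lemma}\label{Lemma: limit}
If $\Delta(x,y)=0$, then there is a matching $(R_n)$ such that $(f_n^{x,z},f_n^{y,z})\in R_n$ for all $n\in\N$ and all $z\in\Str(\mathcal{L})$.
\end{lemma}

\begin{proof}
Choose correspondences $C_j$ with $\dis_{x,y}(C_j)\leq2^{-j}$. For $s,t\in\N^n$, write $s\sim_jt$ if $(s_i,t_i)\in C_j$ whenever $i\equiv0,3\pmod4$, and $s_i=t_i$ for all other $i$. Since $C_j$ is a correspondence, every $s$ is related to some $t$, and every $t$ to some $s$. Moreover, if $s\sim_jt$, then every one-step extension of $s$ is related to a one-step extension of $t$, and conversely. Define
\[
R_n=\bigl\{(f,f')\in Q_n\times Q_n:\ |f(s)-f'(t)|\leq2^{-j}\text{ whenever }j\in\N\text{ and }s\sim_jt\bigr\}.
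\]
This set is closed, hence compact, and it contains $(0,0)$.

We check the conditions of Definition \ref{Definition: matching}. The empty sequence is related to itself for every $j$, which gives (1). Condition (2) follows from the observation on one-step extensions. For (3), suppose that $(e,e')$ and $(f,f')$ belong to $R_n$ and $e\leq f$. Given $t$ and $j$, choose $s\sim_jt$. Then
\[
e'(t)\leq e(s)+2^{-j}\leq f(s)+2^{-j}\leq f'(t)+2^{1-j}.
\]
Letting $j\to\infty$, we get $e'\leq f'$. The reverse implication is symmetric.

Finally, suppose that $s\sim_jt$. Corresponding pairs of $s$ and $t$ have the same second entry, and their first entries are related by $C_j$. The triangle inequality in the spaces $W_k$ gives
\[
|f_n^{x,z}(s)-f_n^{y,z}(t)|\leq\dis_{x,y}(C_j)\leq2^{-j}.
\]
Thus $(f_n^{x,z},f_n^{y,z})\in R_n$.
\end{proof}

The main theorem now follows quickly.

\begin{proof}[Proof of Theorem \ref{Theorem: main}]
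Fix a dense sequence $(z^m)_{m\in\N}$ in $\Str(\mathcal{L})$, and define
\[
\Phi(x)=\bigl(\Theta_n(f_n^{x,z^m})\bigr)_{n,m\in\N}\in Y.
\]
This map is continuous. If $\Delta(x,y)=0$, then Lemma \ref{Lemma: limit} and Proposition \ref{Proposition: homogeneity} give $g\in H$ with $g\cdot\Phi(x)=\Phi(y)$.

Conversely, suppose that $g\cdot\Phi(x)=\Phi(y)$ for some $g\in H$. For each $n$, the identity
\[
g\cdot\Theta_n(f_n^{x,z})=\Theta_n(f_n^{y,z})
\]
holds for a dense set of $z$. Both sides are continuous in $z$, so it holds for every $z\in\Str(\mathcal{L})$. By Lemmas \ref{Lemma: value invariant} and \ref{Lemma: value distance}, $\Delta(x,z)=\Delta(y,z)$ for every $z$. Taking $z=y$, we conclude that $\Delta(x,y)=0$.
\end{proof}

\begin{remark}
In the definition of $\Delta$, one correspondence has to control all the functions $x_k$ uniformly. The distances in \cite{ACKKLS} are instead built from finite pieces of the language. Theorem \ref{Theorem: main} applies to this kind of approximation as well. Indeed, after each $w_k$ is replaced by $2^{-k}w_k$, two structures are approximately isomorphic exactly when their restrictions to every finite sublanguage are.
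\end{remark}

\section{The classification of metric, Banach, and operator spaces}\label{Section: spaces}

To identify the complexities exactly, we combine Theorem \ref{Theorem: main} with the following published results.
\begin{enumerate}
\item[(A)] Isometry of Polish metric spaces \cite{Clemens,GK} and homeomorphism of compact subsets of $[0,1]^\N$ \cite{Zielinski} are complete orbit equivalence relations.
\item[(B)] If $K$ and $K'$ are compact Hausdorff spaces and $d_{BM}(C(K),C(K'))<2$, then $K$ and $K'$ are homeomorphic. This holds for real and for complex scalars \cite{Amir,Cambern}.
\item[(C)] The relations of distance zero for the Gromov--Hausdorff and Lipschitz distances between Polish metric spaces, and for the Banach--Mazur and Kadets distances between separable real Banach spaces, are all Borel reducible to one another \cite{CDK2}.
\end{enumerate}

\subsection{Banach spaces and operator spaces}

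\begin{theorem}\label{Theorem: linear}
The relation $d_{cb}(X,Y)=1$ on separable operator spaces is a complete orbit equivalence relation. So is the relation $d_{BM}(X,Y)=1$ on separable real or complex Banach spaces.
\end{theorem}

\begin{proof}
Both relations preserve the dimension, which is a Borel function. On infinite-dimensional spaces they are classifiable by orbits, by Lemma \ref{Lemma: coding} and Theorem \ref{Theorem: main}. On finite-dimensional spaces the infima defining $d_{cb}$ and $d_{BM}$ are attained, so the relations are complete isometry and isometry, respectively. These are smooth \cite[Corollaries 5.4 and 5.6]{ACKKLS}. Adding a copy of $\mathbb{R}$ with the trivial action to the $H$-space $Y$, we see that both relations are classifiable by orbits.

The lower bound is a known argument, which we recall. Identify $V$ with the space of polynomials in the coordinates of $[0,1]^\N$ with coefficients in $\mathbb{Q}$ or $\mathbb{Q}(i)$. For a nonempty compact set $K\subset[0,1]^\N$, taking suprema over $K$ defines a code for $C(K)$ that depends continuously on $K$. If $K$ and $K'$ are homeomorphic, then $C(K)$ and $C(K')$ are completely isometric. If they are not, then by (B) the Banach--Mazur distance of these spaces is at least $2$, and hence so is their completely bounded distance. Completeness now follows from (A).
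\end{proof}

\subsection{Metric spaces}

\begin{theorem}\label{Theorem: GH}
The relation $E_{GH}$ is a complete orbit equivalence relation. In particular, there is a Borel map $F$ from Polish metric spaces to Polish metric spaces such that $d_{GH}(X,Y)=0$ if and only if $F(X)$ and $F(Y)$ are isometric.
\end{theorem}

\begin{proof}
By \eqref{Equation: GH} and Theorem \ref{Theorem: main}, $E_{GH}$ is classifiable by orbits. It is complete by (C) and Theorem \ref{Theorem: linear}. The last assertion follows from (A).
\end{proof}

Another application of (C) gives the remaining cases.

\begin{corollary}\label{Corollary: others}
The relations of Kadets distance zero between separable real Banach spaces, and of Lipschitz distance zero between Polish metric spaces, are complete orbit equivalence relations.
\end{corollary}

\begin{remark}
Orbits of Polish group actions are Borel, and $E_1$ is not Borel reducible to any orbit equivalence relation \cite{KL}. Theorem \ref{Theorem: GH} therefore contains the two earlier results on $E_{GH}$ from \cite{BDNT} and \cite{CDK1} that had pointed towards it. Our theorems do not extend from distance zero to finite distance. Finite Banach--Mazur distance means isomorphism of Banach spaces, which is a complete analytic equivalence relation \cite{FLR}.
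\end{remark}

\appendix

\section{Existence and uniqueness of generic covers}\label{Appendix: covers}

We prove Lemma \ref{Lemma: covers}. As in Section \ref{Section: tower}, all distances are bounded by $1$.

\begin{proof}[Proof of (1)]
Let $p\colon A\to T$ be a $1$-Lipschitz map on a pseudometric space, and let $(b_i,r_i,t)$ be an extension problem for $p$. For $c\in A$ put
\[
\widehat r(c)=\min\bigl(\{1\}\cup\{r_i+d(b_i,c):1\leq i\leq m\}\bigr).
\]
The triangle inequality shows that $\widehat r(b_i)=r_i$ and that, for $c,c'\in A$,
\begin{equation}\label{Equation: Katetov}
|\widehat r(c)-\widehat r(c')|\leq d(c,c')\leq\widehat r(c)+\widehat r(c'),\qquad d(t,p(c))\leq\widehat r(c).
\end{equation}
We may therefore adjoin to $A$ a point $b$ with $d(b,c)=\widehat r(c)$ and $p(b)=t$. The extended map is $1$-Lipschitz, and $b$ has error zero.

For a fixed tuple $(b_1,\ldots,b_m)$, the data $(r_1,\ldots,r_m,t)$ that form an extension problem with it make up a subset of the separable metric space $[0,1]^m\times T$. Start with one point and adjoin points one at a time. By the usual bookkeeping we obtain a countable space $A$ in which, for every tuple, a dense set of these problems has been solved. Let $M$ be the Hausdorff completion of $A$, and extend $p$ to $M$ by continuity.

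Let $(b_i,r_i,t)$ be an extension problem in $M$, and let $\varepsilon>0$. Choose $b_i'\in A$ within $\varepsilon$ of $b_i$, and set $r_i'=\widehat r(b_i')$. By \eqref{Equation: Katetov}, $(b_i',r_i',t)$ is an extension problem in $A$, and $|r_i'-r_i|\leq\varepsilon$. Some point of $A$ has error less than $\varepsilon$ for this problem. That point has error less than $3\varepsilon$ for the original one.
\end{proof}

\begin{proof}[Proof of (2)]
Fix an extension problem $(b_i,r_i,t)$, and let $c\in M$ have error $\delta$. We claim that adding the point $c$, with prescribed distance $\delta$, gives another extension problem. The inequalities
\[
r_i-\delta\leq d(c,b_i)\leq r_i+\delta\qquad\text{and}\qquad d(t,p(c))\leq\delta
\]
hold by the definition of $\delta$. It remains to see that $\delta\leq r_i+d(c,b_i)$ for each $i$. This follows from
\[
|d(c,b_j)-r_j|\leq d(c,b_i)+|d(b_i,b_j)-r_j|\leq d(c,b_i)+r_i
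\]
and
\[
d(p(c),t)\leq d(c,b_i)+d(p(b_i),t)\leq d(c,b_i)+r_i.
\]
By the claim and genericity, we can choose recursively points $c_k$ of error less than $2^{-k}$ such that $d(c_{k+1},c_k)<2^{1-k}$. Their limit has error zero. The case $m=0$ shows that $p$ is surjective.
\end{proof}

\begin{proof}[Proof of (3)]
Suppose that $b_i\mapsto b_i'$ is an isometry between finite subsets of $M$ and $M'$ such that $p'(b_i')=p(b_i)$. For any $b\in M$, the points $b_i'$, the numbers $d(b,b_i)$, and the point $p(b)$ form an extension problem for $p'$. By (2), the isometry extends to $b$ and remains compatible with $p$ and $p'$. The same is true with $M$ and $M'$ interchanged. A back-and-forth construction along countable dense sets yields an isometry between dense subsets of $M$ and $M'$. Its extension by continuity is the required map $g$.
\end{proof}

\section{Operator spaces as structures}\label{Appendix: linear}

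We prove Lemma \ref{Lemma: coding} for operator spaces. For Banach spaces the proof is the same, with scalars in place of matrices. We use the following perturbation lemma, whose Banach space version is due to Grivaux \cite{Grivaux}.

\begin{lemma}\label{Lemma: perturbation}
Let $(a_i)$ and $(b_i)$ be dense linearly independent sequences in operator spaces $X$ and $Y$. Suppose that $u\colon X\to Y$ is a complete isomorphism with $\|u\|_{cb}<c$ and $\|u^{-1}\|_{cb}<c$. Then there is a complete isomorphism with the same two bounds that maps $\{a_i:i\in\N\}$ onto $\{b_i:i\in\N\}$.
\end{lemma}

\begin{proof}
The complete isomorphisms satisfying the two bounds form an open set $\mathcal{O}$ for the completely bounded norm, and inversion is continuous on $\mathcal{O}$.

Suppose that $v\in\mathcal{O}$ maps a finite set $A\subset\{a_i:i\in\N\}$ into $\{b_i:i\in\N\}$, and that $a_i\notin A$. Choose $\varphi\in X^*$ vanishing on $A$ with $\varphi(a_i)=1$. The map
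\[
v+\varphi(\cdot)\,(b_j-v(a_i))
\]
agrees with $v$ on $A$ and sends $a_i$ to $b_j$. The completely bounded norm of a rank one map equals its norm. So, by the choice of $b_j$, this map can be made as close to $v$ as we like. Applying the same argument to $v^{-1}$, we can also put any given $b_j$ in the image of $\{a_i:i\in\N\}$ by an arbitrarily small perturbation that leaves $v|_A$ unchanged.

Start from $u$ and alternate these two steps, so that every $a_i$ and every $b_j$ is eventually matched. If the sum of the norms of the perturbations is small enough, then the maps converge to an element of $\mathcal{O}$ with the required property.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lemma: coding}]
Elements $v_1,\ldots,v_m$ of $V$ are linearly independent in the coded space if and only if there is a rational $\delta>0$ such that
\[
\Bigl\|\sum_l\lambda_lv_l\Bigr\|\geq\delta\max_l|\lambda_l|\qquad\text{for all }\lambda_1,\ldots,\lambda_m\in\mathbb{Q}(i).
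\]
This is a Borel condition on the code. Hence the dimension is Borel.

Fix an enumeration $(v_m)$ of $V$, and suppose that the coded space $X$ is infinite-dimensional. Let $a_m$ be the first element of $V$ that is within $2^{-m}$ of $v_m$ and is linearly independent of $a_0,\ldots,a_{m-1}$ in $X$. Such an element exists because finite-dimensional subspaces of $X$ are closed and nowhere dense. The sequence $(a_m)$ is dense and linearly independent in $X$, and it depends on the code in a Borel way.

Give $W=\{-\infty\}\cup\mathbb{R}$ the metric which equals $\min\{1,|s-t|\}$ on $\mathbb{R}$ and puts $-\infty$ at distance $1$ from all other points. The language $\mathcal{L}$ has one $m$-ary symbol, with values in $W$, for every $n$ and every tuple $\alpha=(\alpha_1,\ldots,\alpha_m)$ in $M_n(\mathbb{Q}(i))$. We assign to $X$ the structure
\[
x_\alpha(i_1,\ldots,i_m)=\log\Bigl\|\sum_{l=1}^m\alpha_l\otimes a_{i_l}\Bigr\|_{M_n(X)}.
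\]
Let $Y$ be another infinite-dimensional operator space, with sequence $(b_m)$ and structure $y$.

Suppose that a correspondence $C$ has distortion $r<1$. For pairs $(i_l,j_l)\in C$ we have
\[
e^{-r}\Bigl\|\sum_l\alpha_l\otimes a_{i_l}\Bigr\|\leq\Bigl\|\sum_l\alpha_l\otimes b_{j_l}\Bigr\|\leq e^{r}\Bigl\|\sum_l\alpha_l\otimes a_{i_l}\Bigr\|,
\]
first for matrices over $\mathbb{Q}(i)$, and then for all complex matrices by continuity. The assignment $a_i\mapsto b_j$, for $(i,j)\in C$, therefore extends to a complete isomorphism. It shows that $d_{cb}(X,Y)\leq e^{2r}$.

Conversely, suppose that $d_{cb}(X,Y)<e^{2r}$. After rescaling, there is a complete isomorphism $u\colon X\to Y$ with $\|u\|_{cb}<e^r$ and $\|u^{-1}\|_{cb}<e^r$. By Lemma \ref{Lemma: perturbation} we may assume that $u$ maps $\{a_i:i\in\N\}$ onto $\{b_j:j\in\N\}$. Then $\{(i,j):u(a_i)=b_j\}$ is a correspondence of distortion at most $r$.
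\end{proof}

\end{document}
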